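\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{keytheorem}{Theorem}
\renewcommand{\thekeytheorem}{\Alph{keytheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Db}{\mathbf{D}^{\mathrm b}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
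\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{Autoequivalences of 3-folds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper describes the derived autoequivalence group of a smooth minimal
3-fold of general type. Up to shifts the group has four layers: the
automorphism group of the canonical model, its class group, a group of twists
for each curve of singularities, and a local group at each of finitely many
points. Whenever no divisor is contracted to such a point, its local group is
shown to consist of composites of mutation functors. The local input is that
every tilting complex over a modification algebra of a compound Du Val
singularity is a shifted iterated mutation. This holds in every dimension and
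Dynkin type, and the singularity need not be isolated.
\end{abstract}

\section{Introduction}

When the canonical bundle of a smooth projective variety \(X\) is ample, the
derived category \(\Db X\) has only the obvious symmetries: automorphisms, line
bundles and shifts \cite{BO}. If the canonical bundle is only nef and big, then
the morphism \(f\colon X\to Y\) to the canonical model may contract curves, and
these bring in twists and flop functors. The question is whether they bring in
anything else.

For 3-folds there are two difficulties. The local one is that a flop can
involve many curves in any Dynkin type, and here Shimpi's classification of
t-structures \cite{Shi} covers those within one tilt of the perverse heart. The
global one is that \(Y\) can be singular along curves. These carry monodromy,
and they meet each other and the flopping locus at points where the Dynkin type
jumps.

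\subsection*{The autoequivalence group}
Write \(G_0\subset \Aut\Db X\) for the group of autoequivalences whose kernel
is supported on \(X\times_YX\), and which act by tensoring with a line bundle
over the regular locus \(Y_{\mathrm{reg}}\). Let \(G_1\subset G_0\) consist of
those that are the identity over \(Y_{\mathrm{reg}}\), and \(G_2\subset G_1\)
of those that are the identity over the complement of a finite set. Finally let
\(K_y\subset G_2\) consist of those that are the identity over
\(Y\setminus\{y\}\).

\begin{keytheorem}[= \ref{prop:top}, \ref{lem:BGamma}, \ref{prop:curves}, \ref{prop:points}]\label{thmA}
Let \(X\) be a smooth projective 3-fold with \(K_X\) nef and big, and let
\(f\colon X\to Y\) be the morphism to its canonical model.
\begin{enumerate}
\item[(1)] There are isomorphisms
\((\Aut\Db X)/(\mathbb Z\times G_0)\cong\Aut Y\) and \(G_0/G_1\cong\Cl Y\),
where \(\mathbb Z\) acts by shifts.
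\item[(2)] There is an isomorphism \(G_1/G_2\cong\prod_\Gamma B_\Gamma\), where
\(\Gamma\) runs over the irreducible curves in the singular locus of \(Y\).
Here \(B_\Gamma\) is a group of autoequivalences of the resolved transverse
surface at \(\Gamma\). It is generated by twists, one for each monodromy orbit
of vertices in the extended Dynkin diagram.
\item[(3)] We have \(G_2=\prod_yK_y\), with finitely many non-trivial factors.
\item[(4)] If \(f^{-1}(y)\) contains no divisor, then \(K_y\) is the group of
those loops of mutation functors over \(\widehat\OO_{Y,y}\) that are the
identity on the punctured spectrum. If moreover \(y\) is an isolated
singularity, then every loop qualifies.
\end{enumerate}
\end{keytheorem}

Thus if \(f\) contracts no divisor to a point, every autoequivalence of
\(\Db X\) is built from shifts, line bundles, isomorphisms, flops, twists along
divisors and mutation functors. In the proof, automorphisms of \(Y\) are lifted
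by flops, and the groups \(B_\Gamma\) by line bundles and by twists on smooth
birational models of \(X\).

The theorem has two limits. It does not compute \(K_y\) when a divisor is
contracted to \(y\), and it does not give the relations among the twists or
among the mutation functors.

\subsection*{Compound Du Val singularities in any dimension}
A complete local \(\mathbb C\)-algebra with residue field \(\mathbb C\) is
\emph{compound Du Val} (cDV) if its quotient by some regular sequence is a
Kleinian singularity or a smooth surface germ. A non-zero reflexive module \(M\) is
\emph{modifying} if \(\End M\) is Cohen--Macaulay.

\begin{keytheorem}[= \ref{thm:local}]\label{thmB}
Let \(M\) be a modifying module over a cDV singularity \(R\) of any dimension,
isolated or not. Up to shift and multiplicities of summands, every silting
complex over \(\End_RM\) is obtained from \(\End_RM\) by finitely many
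mutations. Consequently every \(R\)-linear derived equivalence between such
algebras is a composite of a shift, mutation functors and their inverses, and a
Morita equivalence given by an element of \(\Cl R\).
\end{keytheorem}

This yields a weaker form of Theorem~\ref{thmA} in all dimensions.

\begin{keytheorem}[= \ref{prop:top}]\label{thmC}
Let \(X\) be smooth and projective with \(K_X\) nef and big. Suppose that its
canonical model \(Y\) has cDV singularities and that the fibres of \(X\to Y\)
have dimension at most one. Then \(\mathbb Z\times G_0\) has finite index in
\(\Aut\Db X\). Over the completion at any closed point of \(Y\), each element
of \(G_0\) is a composite as in Theorem~\ref{thmB}, and these completions
determine it up to \(\Pic Y\).
\end{keytheorem}

\subsection*{Earlier work}
The model for Theorem~\ref{thmA} is the work of Ishii--Uehara \cite{IU} on
surfaces of general type with singularities of type A. For 3-folds the
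generators have long been available: flop functors \cite{Bri,VdB}, twists along
divisors \cite{Hor,Sze}, and mutation functors \cite{IW14,Wem,DW}. Toda
\cite{Tod} showed that equivalences respect the canonical map. The two-term
tilting theory that we use is due to Iyama--Wemyss \cite{IW}.

On the local problem, Hara--Wemyss \cite{HW} classified the t-structures on the
null category of a flop. For the larger `affine' category, Keating--Smith
\cite{KS} classified the spherical objects of the Atiyah flop, and Shimpi
\cite{Shi2} treated all single-curve flops. The survey \cite[\S1.9]{HW2} raises
the multi-curve case.

\subsection*{Induction at infinity}
As in \cite{HW}, we shorten a complex by changing the heart. Its top cohomology
\(N\) defines a convex cone \(C(N)\) in the heart fan, and the chambers that
shorten the complex lie in this cone. The affine fan has chambers on both sides
of the imaginary hyperplane, and none on it. If \(C(N)\) crosses the hyperplane
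or stays away from it, a suitable chamber exists. The difficulty is that
\(C(N)\) may only touch it.

By \cite{Shi}, a point of contact determines a partial contraction. We show
that the top cohomology sheaf vanishes generically along the uncontracted curves. The
problem then localises to the singular points of the partial contraction, which
have smaller Dynkin diagrams, so we can induct. Lemma~\ref{lem:spread} turns
the resulting local mutations into global ones.

\subsection*{Notation and conventions}
Varieties are over \(\mathbb C\), and modules are finitely generated right
modules. We write \(\perf\Lambda\) for the category of perfect complexes and
\(\KK\) for Grothendieck groups. Linear equivalences are understood at the dg
level, and functors are considered up to isomorphism. We write \(T\geq T'\) if
\(\Hom(T,T'[j])=0\) for all \(j>0\). An object is \emph{presilting} if
\(T\geq T\), and \emph{silting} if it also generates. Silting objects with the
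same additive closure are identified.

\section{Chambers and the hyperplane at infinity}

\subsection{Frames}\label{sub:frames}
Let \((R,\m)\) be a complete local Gorenstein normal domain containing a field,
and let \(M\) be a modifying module. Put \(\Lambda=\End_RM\) and
\(\cP=\perf\Lambda\). The module \(M\) is locally free on the regular locus
\cite{AG}, so objects of \(\cP\) restrict there to perfect complexes of
\(\OO\)-modules. This defines a rank function \(\rk\) on \(\KK\cP\).

Since \(\Lambda\cong\RHom_R(\Lambda,R)\) as bimodules, the complex
\(\RHom(T,T)\) is self-dual over \(R\) for every \(T\in\cP\) \cite{IR}. If
\(T\neq0\) is presilting, this complex lies in degrees \(\leq0\), and its dual
lies in degrees \(\geq0\). It is therefore a non-zero maximal Cohen--Macaulay
module in degree \(0\). In particular silting objects are tilting. A presilting
complex over a commutative local ring is a shifted free module, so on the
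regular locus \(T\) is a shift of a non-zero vector bundle.

\begin{definition}
A \emph{frame} is a silting object of \(\cP\) that lies in degree \(0\) on the
regular locus. An object \(W\) is \emph{two-term} over a frame \(V\) if it is
the cone of a morphism in \(\add V\), equivalently if \(V\geq W\geq V[1]\). Two
frames are \emph{adjacent} if one is two-term over the other, and
\emph{connected} if they are joined by a chain of adjacent frames. Adjacent
frames that differ in exactly one indecomposable summand are \emph{mutations}
of each other.
\end{definition}

Every silting object is a shift of a frame. The algebra \(\End V\) of a frame
is reflexive, so it equals \(\End_RM'\), where \(M'\) is the module of sections
of \(V\) on the regular locus. Thus \(M'\) is modifying, and any frame can play
the role of \(\Lambda\). If \(V\) is a mutation of \(\Lambda\), the equivalence
\(\perf\End M'\to\perf\End M\) is a \emph{mutation functor}. It is the identity
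on the regular locus. A \emph{loop} is a composite of mutation functors and
their inverses that starts and ends at \(\add M\).

\subsection{Two-term objects and amplitude}
Fix a frame \(V\), and let \(H\) be the category of finite length
\(\End V\)-modules. Elements \(\theta\in(\KK\cP)_{\mathbb R}\) are linear forms
on \(\KK H\). For \(N\in H\) put
\[
C(N)=\{\theta\mid\theta(N')\geq0\text{ for every quotient }N'\text{ of }N\}.
\]
A two-term silting object \(W\) has a \emph{chamber} \(\sigma(W)\), spanned by
the classes of its summands. It also has a torsion pair \((\cT_W,\cF_W)\) in
\(H\), and the finite length \(\End W\)-modules form the heart
\(\cF_W[1]\ast\cT_W\).

We use three standard facts. They are proved for finite dimensional algebras in
\cite{AIR,DIJ,Asa}, and carry over to \(\End V\) by reduction modulo \(\m\)
\cite{Kim}.
\begin{enumerate}
\item[(T1)] The chambers are the maximal cones of a simplicial fan. A two-term
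presilting object is determined by its class, and it is silting exactly when
this class lies in the interior of a chamber.
\item[(T2)] We have \(N\in\cT_W\) if and only if \(\sigma(W)\subset C(N)\), if
and only if the interior of \(\sigma(W)\) meets \(C(N)\).
\item[(T3)] If \(\cT\subsetneq\cT_W\) is a torsion class, there is a two-term
silting object \(W'\) with \(\cT\subset\cT_{W'}\subsetneq\cT_W\)
\cite[theorem 3.1]{DIJ}.
\end{enumerate}

For a silting object \(W\) and \(T\neq0\), let \(a_W(T)\) and \(b_W(T)\) be the
highest and lowest degrees in the minimal complex of projective
\(\End W\)-modules representing \(T\).

\begin{lemma}\label{lem:amplitude}
Write \(a=a_V(T)\), \(b=b_V(T)\) and \(N=\mathrm H^a(T)/\m\mathrm H^a(T)\), with
cohomology taken over \(\End V\). Let \(W\) be a two-term silting object with
\(N\in\cT_W\). Then \(a_W(T)\leq a\). If moreover \(N\) generates \(\cT_W\) and
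\(\Hom(T,T[a-b])=0\), then \(b_W(T)>b\).
\end{lemma}

\begin{proof}
The interval \([-a,-b]\) is the smallest one outside which \(\Hom(T,Z[j])\)
vanishes for all \(Z\in H\). The same holds for \(W\) and its heart
\(\cF_W[1]\ast\cT_W\).

Every finite length quotient of \(\mathrm H^a(T)\) is filtered by quotients of
\(N\). So for \(Z\in\cF_W\) we have
\(\Hom(T,Z[-a])=\Hom(\mathrm H^a(T),Z)=0\), which gives the first claim.

The functor \(\Hom(T,(-)[-b])\) is right exact on modules, and its value on
\(\mathrm H^a(T)\) is a quotient of \(\Hom(T,T[a-b])\). Under the further
hypotheses it therefore vanishes on \(\cT_W\), which gives the second claim.
\end{proof}

\subsection{Du Val surfaces}\label{sub:duval}
To allow for monodromy we work over a field \(k\) whose algebraic closure is
isomorphic to \(\mathbb C\), such as the function field of a complex curve. Let
\(R\) be a complete local \(k\)-algebra with residue field \(k\) that becomes
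Kleinian, or a smooth surface germ, over \(\bar k\).

Let \(S\to\Spec R\) be the minimal resolution and \(E\) its standard tilting
bundle. Over \(\bar k\), the algebra \(\Pi=\End E\) is Morita equivalent to the
completed affine preprojective algebra, or to \(R\) in the smooth case. Every
\(\Lambda=\End_RM\) is Morita equivalent to \(e\Pi e\) for an idempotent \(e\).

Each element \(w\) of the affine Weyl group defines an ideal \(I_w\) of
\(\Pi_{\bar k}\) of finite codimension. It is an invertible bimodule in the
derived category, and \(I_v\otimes^{\mathbf L}I_w=I_{vw}\) when lengths add.
For a simple reflection it gives the spherical twist along the corresponding
simple module \cite{IR,BIRS}.

\begin{lemma}\label{lem:fan}
The chambers of any frame cover \(\{\rk\neq0\}\), and are locally finite there.
Connected frames are related by finitely many mutations.
\end{lemma}

\begin{proof}
Over \(\bar k\) the chambers are those of an affine intersection arrangement,
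with imaginary hyperplane \(\{\rk=0\}\); see \cite{IW} and \cite[\S4.2]{Shi}.

For \(U_0,U_1\in\add V\), the maps \(U_1\to U_0\) with presilting cone are, by
Nakayama's lemma, the preimage of a Zariski open subset of
\(\Hom(U_1,U_0)\otimes R/\m\). As \(k\) is infinite, this subset has a
\(k\)-point once it is non-empty. So every integral class of non-zero rank lies
in a chamber over \(k\). Distinct silting objects remain distinct over
\(\bar k\), so local finiteness descends too. This proves the first claim.

Frames two-term over \(V\) correspond to chambers of positive rank. A general
line segment between two of these crosses finitely many walls, and each
crossing is a mutation.
\end{proof}

The next lemma extracts what we need from Shimpi's description of the imaginary
hyperplane.

\begin{lemma}\label{lem:model}
Let \(\theta\in(\KK\cP)_{\mathbb R}\) be non-zero with \(\rk\theta=0\). There
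are an \(R\)-linear embedding \(\cP\subset\Db S\), equal to the identity over
the punctured spectrum, and a contraction \(\tau\colon S\to S'\) of a proper
subset of the exceptional curves, with the following properties.
\begin{enumerate}
\item[(1)] The object \(\Lambda\) becomes a bundle \(V\) in the additive
closure of a tilting bundle.
\item[(2)] There are objects \(Q_j\), each supported on a one-dimensional fibre
of \(\tau\), such that \(\cP\) is their orthogonal complement and
\((\KK\cP)_{\mathbb Q}\) is their annihilator.
\item[(3)] If \(\theta\in C(N)\), then \(\Hom_\Lambda(N,\Hom(V,\OO_r))=0\) for
all but finitely many closed points \(r\) outside the contracted curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Inside \(\perf\Pi\), the category \(\cP\) is the orthogonal complement of the
simple modules killed by \(e\). The form \(\theta\) vanishes on these.

First let \(k=\bar k\). By \cite[\S\S4.4--4.5]{Shi}, applied to surfaces,
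\(\theta\) canonically determines an element \(w\) of the finite Weyl group and
a contraction \(\tau\) with the following properties. The reflection functor
\(\Psi\colon\Db S\to\perf\Pi\) defined by \(I_w\) takes every skyscraper sheaf
to a module. The \(\theta\)-stable modules are the \(\Psi\OO_r\) with \(r\)
outside the contracted curves, together with the images of finitely many objects
supported on those curves.

We embed \(\cP\) by \(\Psi^{-1}\). As skyscrapers go to modules,
\(\Psi^{-1}\Pi\) is a vector bundle, giving (1). A simple module killed by
\(e\) is \(\theta\)-stable and does not have the class of a point, giving (2).

The module \(e\Psi\OO_r=\Hom(V,\OO_r)\) is \(\theta\)-stable over \(\Lambda\).
It determines \(r\), because \(\Psi\OO_r\) has no non-zero submodule or quotient
killed by \(e\). If \(\theta\in C(N)\), any map from \(N\) to a stable module
factors through the largest semistable quotient of \(N\). This has finitely
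many stable factors, giving (3).

For general \(k\), the form \(\theta\) is Galois invariant. Hence so are the
ideal \(I_w\) and the set of contracted curves, and both descend. The
assertions can then be checked over \(\bar k\).
\end{proof}

\section{Lowering the top degree}

We keep the setting of \S\ref{sub:duval} until \S\ref{sub:higher}.

\subsection{Spreading out local mutations}
Consider the situation of Lemma~\ref{lem:model}. For a closed point
\(p\in S'\), a subscript \(p\) denotes base change to
\(R_p=\widehat\OO_{S',p}\). Then \(S_p\to\Spec R_p\) is a minimal resolution as
in \S\ref{sub:duval}, with fewer geometric exceptional curves than \(S\).

For \(T\in\cP\) write
\(\cH^j(T)=\mathbf R^j\tau_\ast\mathbf R\mathcal Hom(T,T)\). Its completed
stalk at \(p\) is \(\Hom(T_p,T_p[j])\). The fibres of \(S'\to\Spec R\) have
dimension at most one, so there are exact sequences
\begin{equation}\label{eq:leray}
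0\to\mathrm H^1(S',\cH^{j-1}(T))\to\Hom(T,T[j])\to\mathrm H^0(S',\cH^j(T))\to0,
\end{equation}
in which the first term has finite length. In particular a tilting bundle on
\(S\) restricts to one on \(S_p\). So \(V_p\) generates a category \(\cP_p\) as
in \S\ref{sub:frames}, whose Grothendieck group embeds in that of \(S_p\).

\begin{lemma}\label{lem:spread}
For each closed point \(p\in S'\), let \(W^p\) be a frame of \(\cP_p\)
connected to \(V_p\). If \(T\in\cP\) satisfies \(a_{W^p}(T_p)\leq c\) for all
\(p\), then there is a frame \(W\) of \(\cP\), connected to \(V\), with
\(a_W(T)\leq c\).
\end{lemma}

\begin{proof}
Call a frame \(W\) \emph{local} if \(\cH^j(W)=0\) for \(j\neq0\). Then each
\(W_p\) is a frame, and \(W\) is a vector bundle away from the contracted
curves. The frame \(V\) is local.

Let \(L\) be the pullback of an ample line bundle on \(S'\). It is trivial near
the supports of the \(Q_j\), so tensoring by \(L\) preserves \(\cP\). If \(W\)
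is local and \(m\gg0\), then \(W\geq W\otimes L^m\) by Serre vanishing, and
\(W\otimes L^m\geq W[1]\) because \(\mathrm H^2\) vanishes on \(S'\). Thus
\(W\otimes L^{\pm m}\) are local frames adjacent to \(W\).

It suffices to find a local frame \(W\) connected to \(V\) with \(W_p=W^p\) for
all \(p\). Indeed \(\mathbf R\tau_\ast\mathbf R\mathcal Hom(W,T)\) then lies in
degrees \(\leq c\), and Serre vanishing shows that \(W\otimes L^{-m}\) is as
required for \(m\gg0\).

There is only one frame at a regular point of \(S'\), so we are concerned with
the finitely many singular points. We proceed one adjacency at a time. Suppose
that \(W\) is local, and that \(F^p\) is a frame two-term over \(W_p\) for each
singular \(p\). We construct a local frame \(F\), two-term over \(W\), with
\(F_p=F^p\). Steps in the opposite direction follow by applying this to the
derived duals.

\emph{Choosing the class.} Rational classes on \(S\), and on each \(S_p\), are
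freely specified by a rank and a degree on each exceptional curve. So there is
a class \(\eta\) of positive rank on \(S\) that restricts to a positive
multiple of \([F^p]\) at each singular \(p\). It annihilates every \(Q_j\),
because \(F^p\in\cP_p\). After scaling, we can therefore write
\(\eta=[W_0]-[W_1]\) with \(W_0,W_1\in\add W\).

Choose a closed point \(r\) on each uncontracted exceptional curve, away from
the contracted ones. For \(m\gg0\) there is a map \(W_1\to W_0\otimes L^m\)
that is injective on the fibres at these points. Its cone \(F\) is two-term
over \(W\), is a vector bundle near each \(r\), and has the same local classes
as \(\eta\).

Now replace \(F\) by the direct sum of many copies of \(F\) and a suitable
object of \(\add W\). By Lemma~\ref{lem:fan} we can arrange that \([F]\) lies
in the interior of a chamber, while each \([F_p]\) stays in the interior of
\(\sigma(F^p)\).

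\emph{Choosing the differential.} Write \(F\) as the cone of a map
\(d\colon U_1\to U_0\) in \(\add W\). That \(d\) is injective on the fibres at
the points \(r\) is a non-empty open condition on
\(\Hom(U_1,U_0)\otimes R/\m\). So is the condition that the cone is presilting,
by Lemma~\ref{lem:fan}. Choose \(d\) satisfying both. Then \(F\) is a frame by
(T1).

The sheaves \(\cH^j(F)\) vanish for \(j\geq2\), as \(F_p\) is two-term over
\(W_p\). The sheaf \(\cH^1(F)\) vanishes over the punctured spectrum and near
each \(r\), so it has finite support. It has no sections by \eqref{eq:leray},
so it is zero. Thus every \(F_p\) is presilting, and \(F\) is local by
\S\ref{sub:frames}. Finally \(F_p=F^p\) by (T1).
\end{proof}

\subsection{The induction}
The localisations \(T_p\) of a silting object need not be presilting, so we
induct with a weaker hypothesis.

\begin{proposition}\label{prop:lower}
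Let \(T\in\cP\) be generically non-zero, with cohomology in degrees \(\leq c\)
on the punctured spectrum. Suppose that
\begin{equation}\label{eq:star}\tag{\(\ast\)}
\Hom(T,T[j])\text{ has no non-zero submodule of finite length, for every }j\geq1.
\end{equation}
Then every frame is connected to a frame \(W\) with \(a_W(T)\leq c\).
\end{proposition}

\begin{proof}
We induct on the number of geometric exceptional curves of \(S\). Let \(V\) be
a frame with \(a=a_V(T)>c\), and let \(b\) and \(N\) be as in
Lemma~\ref{lem:amplitude}. Since \(T\) is generically non-zero, we have
\(b_W(T)\leq c\) for every frame \(W\). It therefore suffices to find a frame
connected to \(V\) for which either \(a\) drops, or \(a\) does not rise and
\(b\) does.

On the punctured spectrum, \(T\) is a complex of projectives in degrees
\(\geq b\) with cohomology in degrees \(<a\). So \(\Hom(T,T[a-b])\) has finite
length. As \(a-b\geq1\), it vanishes by \eqref{eq:star}. The closed convex cone
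\(C(N)\) contains \(\sigma(V)\), and there are three cases.

\emph{Case 1: \(C(N)\) contains a vector of negative rank.} Then it meets the
interior of a chamber \(\sigma(W)\) of negative rank. By (T2) and
Lemma~\ref{lem:amplitude} we have \(a_W(T)\leq a\). So \(W[-1]\) is a frame
adjacent to \(V\) with \(a_{W[-1]}(T)\leq a-1\).

\emph{Case 2: the rank is positive on \(C(N)\setminus\{0\}\).} The rank one
slice of \(C(N)\) is compact, so \(C(N)\) contains finitely many chambers. By
(T2) and (T3), the torsion class generated by \(N\) equals \(\cT_W\) for one of
them. Then \(W\) is a frame adjacent to \(V\), and Lemma~\ref{lem:amplitude}
gives \(a_W(T)\leq a\) and \(b_W(T)>b\).

\emph{Case 3: \(C(N)\) contains some \(\theta\neq0\) of rank zero.} This cannot
happen if \(R\) is regular. Apply Lemma~\ref{lem:model} to \(\End V\) and
\(\theta\). Then \(T\) is a complex of vector bundles on \(S\) in degrees
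\(\leq a\). For a general point \(r\) on any uncontracted curve,
\[
\Hom(T,\OO_r[-a])=\Hom(N,\Hom(V,\OO_r))=0.
\]
So the \(a\)th cohomology sheaf of \(T\) vanishes generically along these
curves. It also vanishes over the punctured spectrum of \(R\). Hence for every
closed \(p\in S'\), the complex \(T_p\) has cohomology in degrees \(\leq a-1\)
on the punctured spectrum of \(R_p\).

Moreover \(T_p\) satisfies \eqref{eq:star}. Otherwise some \(\cH^j(T)\) with
\(j\geq1\) would have a non-zero subsheaf of finite length. By
\eqref{eq:leray}, the preimage of its sections would be a non-zero finite
length submodule of \(\Hom(T,T[j])\).

By induction each \(V_p\) is connected to a frame \(W^p\) with
\(a_{W^p}(T_p)\leq a-1\). Lemma~\ref{lem:spread} gives a frame \(W\) connected
to \(V\) with \(a_W(T)\leq a-1\).
\end{proof}

\begin{theorem}\label{thm:surface}
In the setting of \S\ref{sub:duval}, any two frames are related by finitely
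many mutations.
\end{theorem}

\begin{proof}
Let \(T\) be a frame. By Proposition~\ref{prop:lower}, any frame is connected
to some \(V\) with \(a_V(T)\leq0\). As \(T\) is generically non-zero in degree
\(0\), we have \(a_V(T)=0\).

Suppose that \(b_V(T)<0\), and consider the three cases above. The first would
give a frame with \(a<0\). The third would make the zeroth cohomology sheaf of
\(T\) vanish at a point of \(S\). Both are impossible, so the second case
holds. As \(T\) is presilting, Lemma~\ref{lem:amplitude} lets us raise \(b\)
while keeping \(a=0\). Eventually \(a=b=0\), so that \(T\) equals the current
frame. We conclude by Lemma~\ref{lem:fan}.
\end{proof}

\subsection{Higher dimensions}\label{sub:higher}
We pass to higher dimensions by slicing, as in \cite{IW,Kim,Eis}.

\begin{theorem}\label{thm:local}
Theorem~\ref{thmB} holds. Moreover, in its setting the chambers of any frame
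cover \(\{\rk\neq0\}\) and are locally finite there.
\end{theorem}

\begin{proof}
Let \(\bar R\) be a Kleinian or smooth quotient of \(R\) by a regular sequence,
and write a bar for \((-)\otimes^{\mathbf L}_R\bar R\). The algebra
\(\bar\Lambda\) is Cohen--Macaulay, and \(M\) is locally free along the
punctured spectrum of \(\bar R\). So \(\bar\Lambda\) is the endomorphism
algebra of a reflexive \(\bar R\)-module.

By Nakayama's lemma, \(T\geq T'\) if and only if \(\bar T\geq\bar T'\). Thus
frames reduce to frames, and two frames with the same reduction are equal. For
a frame \(V\) we have \(\End\bar V=\overline{\End V}\), so a two-term object
over \(\bar V\) is lifted by lifting its differential. This identifies the
two-term silting objects over \(V\) and \(\bar V\), together with their
chambers and summands. Mutations in either direction therefore lift. The claims
about silting complexes and chambers now follow from Theorem~\ref{thm:surface}
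and Lemma~\ref{lem:fan}.

After composing with a shift and mutation functors, a linear equivalence thus
takes projectives to projectives, and so is a Morita equivalence. Its bimodule
is reflexive, hence determined on the regular locus. There it acts as tensoring
by a line bundle, that is, by an element of \(\Cl R\).
\end{proof}

\section{From local to global}

Let \(f\colon X\to Y\) be a crepant birational morphism from a smooth
projective variety to a normal Gorenstein projective variety. It is an isomorphism over
\(Y_{\mathrm{reg}}\). Define \(G_0\), \(G_1\), \(G_2\) and \(K_y\) as in the
introduction. Elements of \(G_0\) restrict over open subsets of \(Y\), and
their kernels can be glued along an isomorphism on the overlap of two such
subsets.

\subsection{Linear equivalences}
Let \(B\) be an open subset of \(Y\), or the spectrum of a completed local ring
or an open subset of it. Suppose that the fibres over \(B\) have dimension at
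most one. By \cite{VdB} there is a relative tilting bundle \(E\) on \(X_B\),
and \(\cA=f_\ast\mathcal End\,E\) is locally the endomorphism algebra of a
modifying module.

By derived Morita theory, a \(B\)-linear autoequivalence amounts to a perfect
complex \(T\), generating locally over \(B\), together with an isomorphism of
\(\OO_B\)-algebras \(\cA\cong\mathbf Rf_\ast\mathbf R\mathcal Hom(T,T)\).

\begin{lemma}\label{lem:linear}
With \(B\) as above, the following hold.
\begin{enumerate}
\item[(1)] Let \(\Phi\) be linear and equal to the identity over the regular
locus. If \(\Phi E\) lies locally in \(\add E\), then \(\Phi\) is the identity.
This condition on \(\Phi E\) is open on \(B\), and can be checked after
completion.
\item[(2)] If \(B\subset Y\) is open, then every element of \(G_0\) restricts
to a \(B\)-linear autoequivalence.
\item[(3)] Let \(y\) be a closed point of an open \(B\subset Y\). Linear
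autoequivalences over \(B\setminus\{y\}\) and over \(\widehat\OO_{Y,y}\) that
agree on the punctured spectrum are induced by one over \(B\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition says that a perfect complex of \(\cA\)-modules is locally
projective, which is open and is detected by completion. When it holds,
\(\Phi\) is given by a reflexive bimodule that agrees with \(\cA\) in
codimension one.

(2) Restricting \(\Phi\) over affine open sets shows that \(T=\Phi E\)
generates locally, and gives an isomorphism of sheaves of rings
\(\cA\cong\mathbf Rf_\ast\mathbf R\mathcal Hom(T,T)\). This is \(\OO_B\)-linear
over the regular locus, hence everywhere as \(\cA\) is torsion-free. Let
\(\Psi\) be the corresponding linear autoequivalence. The kernel of
\(\Psi^{-1}\Phi\) corresponds to a complex of \(\cA\)-bimodules supported on the
diagonal of \(B\times B\), whose pushforward to \(B\) is \(\cA\) with its two
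usual actions. So it is the diagonal bimodule, and \(\Phi=\Psi\) over \(B\).

(3) The two images of \(E\) glue, by formal gluing of perfect complexes
\cite{Bha}. The endomorphism algebra of the glued object is Cohen--Macaulay, so
its identification with \(\cA\) extends across \(y\).
\end{proof}

\subsection{The top two layers}

\begin{proposition}\label{prop:top}
Theorem~\ref{thmA}\,(1) and Theorem~\ref{thmC} hold.
\end{proposition}

\begin{proof}
An autoequivalence \(\Phi\) acts on the canonical ring, and hence induces some
\(g\in\Aut Y\). For each closed point \(x\), the object \(\Phi\OO_x\) is
supported over \(g(f(x))\) \cite{Tod}.

If \(g\) is trivial, the kernel of \(\Phi\) is therefore supported on
\(X\times_YX\). For \(x\) over \(Y_{\mathrm{reg}}\), the object \(\Phi\OO_x\) is
supported at \(x\), is simple and has no negative self-extensions. So it is a
shift of \(\OO_x\), and \(\Phi\) acts by a shifted line bundle over
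\(Y_{\mathrm{reg}}\) \cite[lemma 4.5, corollary 5.23]{Huy}. Thus
\(\mathbb Z\times G_0\) is the kernel of the map to \(\Aut Y\). The latter group
is finite as \(X\) is of general type.

The map \(G_0\to\Pic Y_{\mathrm{reg}}=\Cl Y\) has kernel \(G_1\), and is
already surjective on \(\Pic X\). In dimension three, for any \(g\in\Aut Y\)
the resolutions \(f\) and \(g\circ f\) are connected by flops over \(Y\)
\cite{Kol}. The flop functors of \cite{Bri} then lift \(g\). This proves
Theorem~\ref{thmA}\,(1).

In the setting of Theorem~\ref{thmC}, elements of \(G_0\) are linear, so
Theorem~\ref{thmB} applies to their completions. If all completions of \(\Phi\)
are trivial, then its class in \(\Cl Y\) is Cartier. After tensoring by the
inverse line bundle, Lemma~\ref{lem:linear}\,(1) shows that \(\Phi\) is the
identity.
\end{proof}

\subsection{Curves of singularities}
From now on \(\dim X=3\). If \(f^{-1}(y)\) contains no divisor, then no crepant
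divisor has centre \(y\), and so \(Y\) is cDV at \(y\) \cite[\S5.3]{KM}.

For an irreducible curve \(\Gamma\) in the singular locus, the ring
\(\widehat\OO_{Y,\Gamma}\) is as in \S\ref{sub:duval} with
\(k=\mathbb C(\Gamma)\), and \(X\) pulls back to its minimal resolution. Let
\(B_\Gamma\) be the group of linear autoequivalences over
\(\widehat\OO_{Y,\Gamma}\) that are the identity on the punctured spectrum.

The indecomposable projectives of \(\Pi=\widehat\cA_\Gamma\) correspond to the
Galois orbits \(i\) of vertices in the extended Dynkin diagram. The extending
vertex is fixed, and the other orbits correspond to the prime divisors
\(D_i\subset X\) over \(\Gamma\). Let \(I_i\subset\Pi\) be the trace ideal of
the projectives other than the \(i\)th. Over \(\bar k\) it is the ideal
\(I_w\), where \(w\) is the longest element of the parabolic subgroup of the
orbit \cite{BIRS}. So it defines an element \(t_i\in B_\Gamma\), the
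\emph{twist} at \(i\).

\begin{lemma}\label{lem:BGamma}
The twists \(t_i\) generate \(B_\Gamma\).
\end{lemma}

\begin{proof}
The mutations of \(\Pi\) are the frames \(t_i^{\pm1}\Pi\). By
Theorem~\ref{thm:surface}, the group generated by the twists therefore acts
transitively on frames. By Lemma~\ref{lem:linear}\,(1), the group \(B_\Gamma\)
acts freely.
\end{proof}

It remains to extend the twists across the special points of \(\Gamma\).

\begin{proposition}\label{prop:curves}
Restriction gives a surjection \(G_1\to\prod_\Gamma B_\Gamma\) with kernel
\(G_2\).
\end{proposition}

\begin{proof}
The kernel is \(G_2\) by Lemma~\ref{lem:linear}\,(1). We lift each twist
\(t_i\in B_\Gamma\) to an element that is trivial at the other curves.

\emph{Step 1: suppose that all fibres have dimension at most one.} Let \(\cI\)
be the kernel of \(\cA\to\Pi/I_i\). This ideal equals \(\cA\) away from
\(\Gamma\), and completes to \(I_i\) at the generic point of \(\Gamma\). So
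outside a finite set it is a local tilting module with endomorphism algebra
\(\cA\), and defines a linear autoequivalence \(t\) there. By
Lemma~\ref{lem:linear}\,(3), it suffices to extend \(t\) over
\(R=\widehat\OO_{Y,y}\) at each remaining point \(y\).

Write \(\Lambda=\widehat\cA_y=\End_RM\). This algebra has finite global
dimension, so \(\widehat\cI_y\) has a class \(\eta\) of positive rank in
\(\KK(\perf\Lambda)\). There are finitely many singular primes \(\mathfrak p\)
of height two. Over \(\widehat R_{\mathfrak p}\), the class \(\eta\) lies in
the interior of the chamber of \(\cI\).

By Theorem~\ref{thm:local}, a small rational perturbation of \(\eta\) keeps
this property and lies in the interior of a chamber of \(\Lambda\). Let \(T\)
be the corresponding tilting module. By (T1), the modules \(T\) and \(\cI\) have
the same additive closure over each \(\widehat R_{\mathfrak p}\). At regular
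primes both are projective.

The algebra \(\End T=\End_RM'\) is Cohen--Macaulay. It is derived equivalent to
\(\Lambda\), so it has finite global dimension. For two such algebras in
dimension three, \(P=\Hom_R(M,M')\) is a tilting \(\Lambda\)-module with
endomorphism algebra \(\End_RM'\) \cite{IR,IW14}. As \(P\) is reflexive, it is a
progenerator on the punctured spectrum. Define
\[
\Phi_y=\RHom_\Lambda(P,-)\otimes^{\mathbf L}_{\End M'}T .
\]
This autoequivalence is the identity on the regular locus. On the punctured
spectrum \(\Phi_y\Lambda\) lies locally in \(\add\cI\), so
Lemma~\ref{lem:linear}\,(1) applies to \(t^{-1}\Phi_y\). Hence \(\Phi_y\)
extends \(t\).

\emph{Step 2: the general case, for \(i\neq0\).} Run the minimal model
programme for \((X,\epsilon D_i)\) over \(Y\). By the negativity lemma it
contracts \(D_i\). So after finitely many flops we reach a model \(X'\), smooth
by \cite{Kol}, with a contraction \(X'\to Y'\) whose exceptional locus is
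\(D_i\). The image of \(D_i\) is a curve dominating \(\Gamma\), so the fibres
have dimension at most one.

Apply Step 1 to \(X'\to Y'\) and the twist for \(D_i\), then conjugate by the
flop functors. These are the identity outside finitely many fibres, so we get
an element of \(G_1\) that is trivial at the other curves. At \(\Gamma\) it is
\(t_i\). Indeed, over \(\bar k\) both are the same word in the spherical twists
along the sheaves \(\OO_C(-1)\), for \(C\) in the orbit \(i\).

\emph{Step 3: the general case, for \(i=0\).} Let \(Z\) be the combination of
the \(D_j\) that restricts to the fundamental cycle over \(\Gamma\). Tensoring
by \(\OO_X(-Z)\) is an element of \(G_1\) that is trivial at the other curves.

Over \(\widehat\OO_{Y,\Gamma}\) this bundle is globally generated, so \(E(-Z)\)
is two-term over \(E\). Its chamber is the translate of the fundamental chamber
by the highest root, up to sign. By (T1) and Lemma~\ref{lem:linear}\,(1), the
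functor is therefore given by \(I_v\), where \(v\) is this translation or its
inverse.

The element \(v\) is a product, with lengths adding, of \(s_0\) and the
reflection \(s\) in the highest root. The element \(s\) is Galois invariant and
lies in the finite Weyl group. So it is a product, with lengths adding, of
longest elements of orbits \(j\neq0\) \cite{Ste}. Hence \(t_0\) is a word in
\(\OO_X(-Z)\) and the \(t_j\) with \(j\neq0\), all of which lift.
\end{proof}

\subsection{Points}

\begin{proposition}\label{prop:points}
Theorem~\ref{thmA}\,(3) and (4) hold.
\end{proposition}

\begin{proof}
Suppose that \(f^{-1}(y)\) contains no divisor, and write
\(R=\widehat\OO_{Y,y}\). By Lemma~\ref{lem:linear}, completion identifies
\(K_y\) with the group of \(R\)-linear autoequivalences that are the identity
on the punctured spectrum. Factor such an autoequivalence by
Theorem~\ref{thmB}. Mutation functors are the identity on the regular locus, so
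the shift and the element of \(\Cl R\) are trivial. The autoequivalence is
therefore a loop. If \(y\) is an isolated singularity, then the punctured
spectrum is regular and every loop is the identity on it. This proves (4).

The group \(K_y\) is trivial at regular points. Outside a finite set of
singular points, we have \(R\cong\bar R[[z]]\) with \(\bar R\) Kleinian
\cite{Rei}. The product resolution then admits no flops, so it is the given one. As in the proof
of Theorem~\ref{thm:local}, a frame is determined by its reduction, so it has
the form \(\bar T[[z]]\). If this is projective on the punctured spectrum, then
\(\bar T\) is projective. So \(K_y\) is trivial at these points too.

An element of \(G_1\) that is the identity locally over \(Y\) is given by a
line bundle on \(Y\) with trivial class in \(\Cl Y\), and so is the identity.
In particular the groups \(K_y\) commute with each other, and their product
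embeds in \(G_2\).

Finally, let \(\Phi\) be the identity outside a finite set \(F\). For
\(y\in F\), glue \(\Phi\) over \((Y\setminus F)\cup\{y\}\) to the identity over
\(Y\setminus\{y\}\), to get \(\Phi_y\in K_y\). Then
\(\Phi^{-1}\prod_{y\in F}\Phi_y\) is the identity locally over \(Y\), hence is
the identity. This proves (3), and completes the proof of Theorem~\ref{thmA}.
\end{proof}

\end{document}
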